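\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\cW}{\mathscr{W}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\ba}{\mathbf{a}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\av}{av}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
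\theoremstyle{definition}
\newtheorem*{defin}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Congruence kernel for norm one groups]{On the congruence kernel for norm one groups of division algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a central division algebra of degree $n$ over a number field $K$, and let $G=\SL_{1,D}$. Let $S$ be a set of places that contains the archimedean ones and no nonarchimedean place where $G$ is anisotropic. We prove that the congruence kernel $C^{(S)}(G)$ is central, hence finite, whenever $G$ has rank at least two at some place of $S$. This proves Serre's conjecture for all inner forms of type $\mathsf{A}_{n-1}$ over number fields when $n\neq 2,4$. Earlier results for $\SL_{1,D}$ required $S$ to have positive Dirichlet density, whereas here $S$ may consist of the archimedean places alone.
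\end{abstract}

\maketitle

\section{Introduction}\label{S:Intro}

Let $K$ be a number field, $V^K$ its set of places, and $V^K_\infty$ the subset of archimedean places. Let $G$ be an absolutely almost simple simply connected $K$-group, and let $V^K_\infty\subset S\subset V^K$. The subgroups of finite index in the $S$-arithmetic group $G(\cO(S))$ define a group topology on $G(K)$, and so do the congruence subgroups. We write $\widehat G^{(S)}$ and $\overline G^{(S)}$ for the two completions. They fit into an exact sequence
$$
1\to C^{(S)}(G)\longrightarrow \widehat G^{(S)}\stackrel{\pi}{\longrightarrow}\overline G^{(S)}\to 1 .
$$
The profinite group $C^{(S)}(G)$ is the \emph{congruence kernel}. It is trivial exactly when every subgroup of finite index in $G(\cO(S))$ is a congruence subgroup. Let $\cA$ be the finite set of nonarchimedean places at which $G$ is anisotropic. The higher rank part of Serre's conjecture \cite{Serre} reads as follows:

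\begin{center}
\emph{if $\rk_S G:=\sum_{v\in S}\rk_{K_v}G\geqslant 2$ and $S\cap\cA=\varnothing$, then $C^{(S)}(G)$ is finite.}
\end{center}

\noindent The conjecture is known for $K$-isotropic groups (Raghunathan \cite{Rag1}, \cite{Rag2}) and for many anisotropic ones; see the survey \cite{PR-Sur}. To our knowledge, it has not been proved for any finite $S$ when $G=\SL_{1,D}$ is the norm one group of a central division algebra.

For these groups the known results concern large infinite sets $S$. Prasad and Rapinchuk proved that $C^{(S)}(G)$ is trivial when $S$ is cofinite \cite{PR-Met}, and later when $S$ contains almost all of a generalized arithmetic progression \cite[Theorem B]{PR}. Radhika and Raghunathan \cite{RadRag} allowed a set of density zero to be removed from the progression, and Rapinchuk and Tralle \cite{RT} extended their result to the other types. The strongest result so far is due to Rapinchuk \cite{R26} and uses work of Cao and Wang; for inner forms it gives triviality whenever $S$ has positive Dirichlet density. The arguments of \cite{PR}, \cite{RT} and \cite{R26} rest on almost strong approximation in tori, which fails for every finite $S$. Our main result imposes no condition on the size of $S$. We let $\mu_K$ denote the group of roots of unity in $K$.

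\begin{thmA}
Let $D$ be a central division algebra over a number field $K$, let $G=\SL_{1,D}$, and let $S\subset V^K\setminus\cA$ be a finite or infinite set containing $V^K_\infty$. Assume that $\rk_{K_v}G\geqslant 2$ for some $v\in S$. Then $C^{(S)}(G)$ is central in $\widehat G^{(S)}$, and is a finite cyclic group of order dividing $|\mu_K|$. It is trivial if $S$ contains a nonarchimedean place, or a real place at which $D$ splits.
\end{thmA}

For example, let $D$ be a central division algebra of degree $n\geqslant 3$ over $\Q$ that splits over $\R$. The norm one elements of an order of $D$ form a cocompact lattice in $\SL_n(\R)$, and Theorem A says that all its subgroups of finite index are congruence subgroups.

If $D$ has degree $3$ or degree at least $5$, the rank hypothesis holds at every archimedean place. Together with the isotropic case, this gives the following.

\begin{thmB}
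Let $G$ be a simply connected inner form of type $\mathsf A_{n-1}$, $n\geqslant 3$, over a number field $K$, and let $V^K_\infty\subset S\subset V^K\setminus\cA$.

$(i)$ If $n\neq 4$, then $C^{(S)}(G)$ is central and finite. Thus Serre's conjecture holds for $G$.

$(ii)$ If $S$ is infinite, then $C^{(S)}(G)$ is trivial.
\end{thmB}

We prove nothing here about quaternion algebras, outer forms or function fields; see Remark \ref{R:limits}.

As in \cite{Serre} and \cite[\S 3]{PR}, centrality will come from commuting elements, but we use only pairs of a special kind. For a suitable integer $\lambda\neq 0,1$, consider the hypersurface
\begin{equation}\label{E:X}
X=\{t\in G \mid \Nrd(t-\lambda)=(1-\lambda)^n\},\qquad n=\deg D .
\end{equation}
For $t\in X$, the element $t^\sharp=(t-\lambda)/(1-\lambda)$ lies in $G$ and commutes with $t$. If $\lambda$ is $p$-adically close to $1$, then $t^\sharp$ is $p$-adically farther from the identity than $t$. In \S\ref{S:Crit} we show that if the congruence kernel is not central, then the relations $[t,t^\sharp]=1$ confine these elements $t$ to a very small part of a finite quotient of an arithmetic group. In \S\ref{S:Upper} we bound from above the number of points of $X$ of a given size that can be so confined. In \S\ref{S:Lower} we construct more points than this bound allows. The theorems follow in \S\ref{S:Proof}.

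Several ingredients come from earlier work. The passage to simple quotients of the congruence kernel goes back to Rapinchuk (see \cite[Proposition 2.9]{PR} and the references there). The decay of matrix coefficients that we use is due to Howe (see \cite{HT}, \cite{Oh}), and Quint \cite{Quint} applied such bounds to the growth of discrete subgroups. By itself this decay gives exactly the exponent of our lower bound, so a further power saving is needed. We obtain it from a Cauchy--Schwarz argument related to Gromov's observation that random groups collapse at density above $1/2$ \cite{Gromov}, combined with an induction on dimension in the manner of Larsen and Pink \cite{LP}. Polynomials with prescribed unit values were used to produce large class numbers by Ankeny, Brauer and Chowla \cite{ABC}. Counting conjugates by means of torus orbits is classical; cf.\ \cite{ELMV}.

\section{Preliminaries on the congruence kernel and its central quotient}\label{S:Prelim}

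From now on, $D$ is a central division $K$-algebra of degree $n\geqslant 3$ and $G=\SL_{1,D}$. For a place $u$ we put $D_u=D\otimes_K K_u$ and let $|\cdot|_u$ be the normalized absolute value. For nonarchimedean $u$ we let $\varpi_u$ be a uniformizer of the valuation ring $\cO_u$. If $\rk_S G>0$, strong approximation identifies $\overline G^{(S)}$ with $G(\A(S))$, where $\A(S)$ is the ring of adeles without the components in $S$. We refer to \cite{PlRa} for this and for other standard facts on arithmetic groups.

The Margulis--Platonov conjecture is a theorem for $G$ (see \cite{Segev}, \cite{SS}, \cite{R-MP}), so the following known results hold unconditionally.

\begin{prop}\label{P:known}
Let $V^K_\infty\subset S\subset V^K\setminus \cA$ with $\rk_S G>0$.

{\rm (a)} {\rm (\cite[Lemma 6.2]{Rag1}; cf.\ \cite[\S5]{PR})} If $S\subset S'\subset V^K\setminus\cA$, then the natural homomorphism $\widehat G^{(S)}\to\widehat G^{(S')}$ maps $C^{(S)}(G)$ onto $C^{(S')}(G)$.

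{\rm (b)} {\rm (\cite[Main Theorem]{PR-Met}, \cite[\S3]{PR-Sur})} Let $S$ be finite. Suppose that a topological central extension of $G(\A(S))$ by a profinite group $\mu$ has a splitting over $G(K)$ with dense image. Then $\mu$ is cyclic of order dividing $|\mu_K|$. It is trivial if $S$ contains a nonarchimedean place, or a real place at which $D$ splits.

{\rm (c)} {\rm (\cite[Propositions 2.2, 2.5 and Theorem 4.3]{PR})} Let $C'\subset C^{(S)}(G)$ be a closed normal subgroup of $\widehat G^{(S)}$. Suppose that for all but finitely many $w\notin S$, the group $G(K_w)$ fixes every conjugacy class of $C^{(S)}(G)/C'$. Then $C^{(S)}(G)/C'$ is central in $\widehat G^{(S)}/C'$.
\end{prop}

Until the end of \S\ref{S:Lower} we work under the following assumption, to which Theorem A will be reduced:
\begin{equation}\tag{$*$}\label{E:star}
\parbox{12.5cm}{$S=V^K_\infty\cup\{v\}$ and $D_v=M_m(\Delta)$ with $m\geqslant3$, where either $\Delta=K_v$, or $K_v=\R$ and $\Delta$ is the algebra of Hamilton quaternions.}
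\end{equation}
The place $v$ may be archimedean. Put $d=n/m\in\{1,2\}$. Fix an $\cO(S)$-order of $D$, and let $\Gamma$ be its group of norm one elements. This is a cocompact lattice in $G_S=\prod_{u\in S}G(K_u)$. Since $n$ is the least common multiple of the local indices of $D$, we can fix a place $u_0$ at which the index $d_0$ is at least $3$. Clearly $u_0\notin S$.

Write $\widehat G=\widehat G^{(S)}$ and $C=C^{(S)}(G)$, and let $C_1$ be the closure of $[\widehat G,C]$. Our goal is to show that $C_1$ is trivial. The group $\widetilde G=\widehat G/C_1$ is a central extension of $G(\A(S))$ by $\mu=C/C_1$. By Proposition \ref{P:known}(b), $\mu$ is cyclic, and its order $\nu$ divides $|\mu_K|$. We regard $G(K)$ as a subgroup of both $\widehat G$ and $\widetilde G$.

\begin{lemma}\label{L:symbol}
Let $u\notin S$ be a place with $D_u=M_n(K_u)$.

{\rm (a)} The preimages in $\widetilde G$ of $G(K_u)$ and of $G(\A(S\cup\{u\}))$ commute elementwise.

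{\rm (b)} Assume that $u$ is unramified over $\Q$ and prime to $2\nu$. Let $t=\diag(t_1,\dots,t_n)\in\SL_n(\cO_u)$ be such that $t_1/t_2$ generates $\cO_u^\times/(\cO_u^\times)^\nu$. Then the commutator of lifts of $\diag(\varpi_u,\varpi_u^{-1},1,\dots,1)$ and $t$ generates $\mu$.
\end{lemma}

\begin{proof}
(a) The commutator of lifts is a bimultiplicative pairing with values in $\mu$, and $G(K_u)$ is perfect.

(b) By the theorem of Moore and Matsumoto \cite{Moore}, \cite{Mats}, the induced extension of $\SL_n(K_u)$ is the pushout of the metaplectic extension along a homomorphism $\theta\colon\mu(K_u)\to\mu$. Moreover, the commutator in question is $\theta((\varpi_u,t_1/t_2)_u)^{\pm1}$, where $(\,,)_u$ is the norm residue symbol with values in the group $\mu(K_u)$ of roots of unity of $K_u$.

The extension $\widetilde G/\mathrm{Im}\,\theta$ splits over $G(K_u)$, and by (a) the image of the splitting is a closed normal subgroup. Dividing by it, we get a central extension of $G(\A(S\cup\{u\}))$ by $\mu/\mathrm{Im}\,\theta$ in which $G(K)$ is dense. So $\theta$ is onto by Proposition \ref{P:known}(b). Under our assumptions $\mu(K_u)$ is identified with the multiplicative group of the residue field, and $(\varpi_u,t_1/t_2)_u$ with the residue of $(t_1/t_2)^{\pm1}$. As $\theta$ kills $\nu$th powers, the assertion follows.
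\end{proof}

\section{A test for centrality}\label{S:Crit}

\begin{defin}
A \emph{datum} $(w,e,U,\sigma)$ consists of the following.
\begin{itemize}
\item A place $w\notin S$, unramified over $\Q$ and lying over a prime $p\nmid 2\nu$, with an identification $D_w=M_n(K_w)$. We write $G(p^i)$ for the congruence subgroup of $\SL_n(\cO_w)$ modulo $p^i$.
\item An integer $e\geqslant 1$ and an open subgroup $U=U^w\times G(p^e)$ of the closure of $\Gamma$ in $G(\A(S))$, where $U^w\subset G(\A(S\cup\{w\}))$.
\item A continuous homomorphic section $\sigma\colon U\to\widetilde G$.
\end{itemize}
\end{defin}

Given a datum, we put
$$
j=e+2,\qquad \lambda=1-p^j,\qquad t^\sharp=\frac{t-\lambda}{1-\lambda}=1+p^{-j}(t-1),
$$
and define $X$ by (\ref{E:X}). For $t\in G(K)\cap U$ we put $\kappa(t)=t\sigma(t)^{-1}\in\mu$. For $k\geqslant 2j$, let $\cT_k\subset\Gamma$ be the set of $t\in X(K)$ such that

\smallskip

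(T1) $t\in U$ and $t^\sharp\in U$;

(T2) $p^{-k}(t-1)$ lies in $M_n(\cO_w)$ and is not scalar modulo $p$;

(T3) $\kappa(t)=1$.

\smallskip

\noindent Shrinking $U^w$ leaves $X$ unchanged and can only make $\cT_k$ smaller.

Let $\cP$ be the set of \emph{nonnegative} functions on $\Gamma$ of the form $\psi(\gamma)=\langle\rho(\gamma)\xi,\xi\rangle$, where $\rho$ is a finite-dimensional unitary representation with finite image and $\|\xi\|=1$. This set is convex. We write $\av(\psi)$ for the average of $\psi$ over a finite quotient through which it factors. It equals the squared norm of the projection of $\xi$ to the invariant vectors.

\begin{prop}\label{P:crit}
If $C$ is not central, then there is a datum with the following property. For every integer $M\geqslant1$ and every $k\geqslant2j$ with $k\equiv e\pmod 2$ and $\cT_k\neq\varnothing$, there exists $\psi\in\cP$ such that
$$
\av(\psi)\ll p^{-kM}\qquad\text{and}\qquad \psi(t)\gg1\ \text{ for all }\ t\in\cT_k .
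$$
The implied constants may depend on $M$, but not on $k$ or $t$.
\end{prop}

\begin{proof}
\emph{Step 1: the datum.} By assumption $C_1\neq\{1\}$. Let $\mathscr N$ be the set of open normal subgroups of $C_1$ with simple quotient, and let $C'$ be their intersection. Then $C'$ is normal in $\widehat G$ and $C'\neq C_1$, so $C/C'$ is not central.

Let $w\notin S$ be unramified over $\Q$, prime to $2\nu$, and split for $D$. Put $\widehat G_w=\pi^{-1}(G(K_w))$, and suppose that all orbits of $\widehat G_w$ on $\mathscr N$ are finite. Then $C/C'$ is an inverse limit of finite quotients on which $\widehat G_w$ acts. The group $G(K_w)$ has no proper subgroups of finite index, so it fixes all conjugacy classes of these quotients, hence all conjugacy classes of $C/C'$. By Proposition \ref{P:known}(c), this cannot happen for every such $w$. We can therefore fix $w$ and $N\in\mathscr N$ such that the $\widehat G_w$-orbit of $N$ is infinite. Put $\Phi=C_1/N$.

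As $N$ is open in $C$, there is an open normal subgroup $\widehat N$ of the profinite completion $\widehat\Gamma$ with $\widehat N\cap C\subset N$. It normalizes $N$, because $[\widehat N,C_1]\subset N$. So the image $J\subset G(K_w)$ of the normalizer of $N$ in $\widehat G_w$ is open. It is a proper subgroup, since the $C$-orbit of $N$ is finite. By a theorem of Tits \cite{Pr}, a proper open subgroup of $\SL_n(K_w)$ is compact. We choose the identification $D_w=M_n(K_w)$ so that $J\subset\SL_n(\cO_w)$.

The quotient map $C_1\to\Phi$ extends to a continuous homomorphism $\varphi\colon C_1\widehat N\to\Phi$ that is trivial on $\widehat N$. Choose an open subgroup $U=U^w\times G(p^e)$ of $\pi(\widehat N)$, and put $\widehat U=C_1\widehat N\cap\pi^{-1}(U)$. Since $\widehat U\cap C=C_1$, the map $\widehat U/C_1\to U$ is an isomorphism. We let $\sigma$ be its inverse.

\smallskip

\emph{Step 2: the relation imposed by $t^\sharp$.} Let $\widehat U_k$ be the preimage of $U^w\times G(p^k)$ in $\widehat U$. It is an open normal subgroup of $\widehat U$, and by (T1)--(T3) it contains $\cT_k$. Divide $\cT_k$ into classes according to the residue of $Y=p^{-k}(t-1)\in M_n(\cO_w)$ modulo $p^j$. The number of classes is bounded independently of $k$. Fix a nonempty class $\cT$.

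For $t\in\cT$ put $s(t)=(t^\sharp)^\nu$. Since $\pi^{-1}(U)/C_1\simeq\mu\times U$, we have $s(t)\in\widehat U$. At $w$ we have
$$
s(t)\equiv 1+\nu p^{k-j}Y \pmod{p^k},
$$
so the coset $s(t)\widehat U_k$ is the same for all $t\in\cT$. Pick $t_0\in\cT$ and put, in $M_n(K_w)$,
$$
Z=p^{j-k}\log s(t_0),\qquad \gamma_0=\exp(p^eZ)\in G(p^e).
$$
The matrix $Z$ is integral and is not scalar modulo $p$. Let $\gamma\in\widehat U$ be a lift of $\gamma_0$, and let $Q=p^{k-2e-2}$. Then $\gamma_0^Q$ is the $w$-component of $s(t_0)$, so
\begin{equation}\label{E:coset}
s(t)\in\gamma^Q\widehat U_k\qquad\text{for all } t\in\cT .
\end{equation}

Choose $g_1\in\SL_n(\cO_w)$ such that the $(n,1)$ entry of $g_1^{-1}Zg_1$ is a unit. Put
$$
g_0=g_1\diag(p^{-(k-e)/2},1,\dots,1,p^{(k-e)/2}),
$$
and let $g\in\widehat G_w$ be a lift of $g_0$. We have $g_0^{-1}G(p^k)g_0\subset G(p^e)$, and we claim that $g^{-1}\widehat U_kg\subset\widehat U$. Indeed, in $\widetilde G$ the element $g$ commutes with $\sigma(U^w)$ by Lemma \ref{L:symbol}(a). Furthermore, $y\mapsto g^{-1}\sigma(y)g\cdot\sigma(g_0^{-1}yg_0)^{-1}$ is a continuous homomorphism from the pro-$p$ group $G(p^k)$ to $\mu$, and is trivial because $p\nmid\nu$. This proves the claim.

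We can now define homomorphisms
$$
\varphi_i\colon\widehat U_k\to\Phi,\qquad \varphi_i(y)=\varphi(g^{-1}\gamma^{-i}y\gamma^ig)\qquad(i\in\Z).
$$
Since $t$ commutes with $s(t)$, it follows from (\ref{E:coset}) that
\begin{equation}\label{E:conj}
\varphi_i(t)\ \text{ and }\ \varphi_{i+Q}(t)\ \text{ are conjugate in }\Phi\quad\text{for all } t\in\cT,\ i\in\Z .
\end{equation}
On the other hand, the kernel of $\varphi_i|C_1$ is $N_i=\gamma^igNg^{-1}\gamma^{-i}$, and
\begin{equation}\label{E:distinct}
N_i=N_{i'}\quad\Longrightarrow\quad p^2Q\mid i-i' .
\end{equation}
To see this, let $l=i-i'\neq0$. The equality $N_i=N_{i'}$ implies that $g_0^{-1}\gamma_0^lg_0$ lies in $J$, hence is integral. Its $(n,1)$ entry has valuation $\mathrm{ord}_p(l)+e-(k-e)$, so $p^{k-2e}=p^2Q$ divides $l$.

\smallskip

\emph{Step 3: many independent constraints.} We construct a finite group $\Psi$ and a nonempty conjugation-invariant proper subset $\Theta\subset\Psi$, both depending only on $\Phi$, and a continuous surjective homomorphism
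\begin{equation}\label{E:onto}
(\theta_0,\dots,\theta_{r-1})\colon\widehat U_k\to\Psi^r,\qquad r\gg p^k,
\end{equation}
that maps $\cT$ into $\Theta^r$.

If $\Phi$ is nonabelian, let $\Psi=\Phi\times\Phi$, and let $\Theta$ be the set of pairs of conjugate elements. Take $r=Q$ and $\theta_i=(\varphi_i,\varphi_{i+Q})$. By (\ref{E:distinct}), the subgroups $N_0,\dots,N_{2Q-1}$ are distinct, so already $C_1$ maps onto $\Psi^r$.

If $\Phi=\F_\ell$ for a prime $\ell$, let $\Psi=\F_\ell$, $\Theta=\{0\}$ and $\theta_i=\varphi_{i+Q}-\varphi_i$. Conjugation by $\gamma$ defines an operator $A$ on $\mathrm{Hom}(\widehat U_k,\F_\ell)$ with $A\varphi_i=\varphi_{i+1}$. Its order is a power of $p$, because $\gamma^{p^{k-e}}\in\widehat U_k$. If we had $A^Q\theta_0=\theta_0$, then $\varphi_{\ell Q}=\varphi_0+\ell\theta_0=\varphi_0$, contradicting (\ref{E:distinct}). So the $A$-orbit of $\theta_0$ has size $p^a>Q$. Let $r$ be the degree of the minimal polynomial of $A$ on $\F_\ell[A]\theta_0$. This polynomial divides $T^{p^a}-1$ but not $T^{p^{a-1}}-1$. If $\ell=p$, then $r>p^{a-1}$. If $\ell\neq p$, the polynomial vanishes at a primitive $p^a$th root of unity, so $r$ is at least the order of $\ell$ modulo $p^a$, which is $\gg p^a$. In both cases $r\gg p^k$, and $\theta_0,\dots,\theta_{r-1}$ are linearly independent.

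In either construction, (\ref{E:conj}) shows that $\cT$ is mapped into $\Theta^r$.

\smallskip

\emph{Step 4: the function.} The group $\Lambda=G(K)\cap\widehat U_k$ has finite index in $\Gamma$ and is dense in $\widehat U_k$, so (\ref{E:onto}) maps it onto $\Psi^r$. For a nontrivial irreducible character $\chi$ of $\Psi$, consider the positive definite function
$$
f_\chi=\frac1{r\chi(1)}\sum_{i=0}^{r-1}\chi\circ\theta_i
$$
on $\Lambda$. The function $1_\Theta-|\Theta|/|\Psi|$ is a linear combination of these characters, and is a positive constant on $\Theta$. Hence $\max_\chi|f_\chi(t)|\gg1$ for $t\in\cT$.

In the expansion of $|f_\chi|^{2M}$, any term in which some index occurs exactly once has average zero. At most $M^{2M}r^M$ terms remain, each bounded by $r^{-2M}$. So $|f_\chi|^{2M}$ has average $\ll p^{-kM}$. Its extension by zero to $\Gamma$ belongs to $\cP$, as one sees by taking tensor products and inducing, and the extension does not increase the average. We take for $\psi$ the arithmetic mean of these extensions over all $\chi$ and all classes $\cT$.
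\end{proof}

\section{Matrix coefficients on subvarieties: an upper bound}\label{S:Upper}

In this section $\lambda\in K\setminus\{0,1\}$ is arbitrary, and $X$ is given by (\ref{E:X}). Let $\alpha=2$ if $v$ is archimedean, and $\alpha=\varpi_v^{-1}$ otherwise. Put
$$
\ba=\diag(\alpha,1,\dots,1,\alpha^{-1})\in\SL_m(\Delta)=G(K_v),\qquad q=|\alpha|_v^{d^2},\qquad h=2m-2 .
$$
Thus $q$ is the module of $\alpha$ on $\Delta$. The formula for Haar measure in the Cartan decomposition gives
\begin{equation}\label{E:vol}
\vol(\cC'\ba^{\pm x}\cC')\ll q^{hx}\qquad(x=0,1,2,\dots)
\end{equation}
for every compact $\cC'\subset G_S$. Fix a compact set $\cC\subset G_S$ with $\Gamma\cC=G_S$, and put
$$
\Omega_x=\Gamma\cap\cC\ba^x\cC^{-1}.
$$
Then
\begin{equation}\label{E:Omega}
|\Omega_x|\ll q^{hx}\qquad\text{and}\qquad\Omega_{z+y}\subset\Omega_z\Omega_y .
\end{equation}
The first assertion follows from (\ref{E:vol}). For the second, let $t=c_1\ba^{z+y}c_2^{-1}\in\Gamma$ with $c_1,c_2\in\cC$, and write $c_1\ba^z=bc_3$ with $b\in\Gamma$ and $c_3\in\cC$. Then $b\in\Omega_z$ and $b^{-1}t\in\Omega_y$.

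Implied constants in this section may depend on $\cC$, but never on $\psi$.

\begin{prop}\label{P:upper}
There exist $\delta>0$ and a neighborhood $W$ of the identity in $G(K_{u_0})$, both independent of $\cC$, such that
$$
\sum_{t\in\Omega_x\cap X\cap W}\psi(t)\ll q^{(h-1-\delta)x}
$$
for all $x\geqslant0$ and all $\psi\in\cP$ with $\av(\psi)\leqslant q^{-2x}$.
\end{prop}

The proof requires three lemmas.

\begin{lemma}\label{L:energy}
If $\psi\in\cP$ and $\av(\psi)\leqslant q^{-2y}$, then
$$
\sum_{c,c'\in\Omega_y}\psi(c'^{-1}c)\ll(1+y)^2q^{2(h-1)y}.
$$
\end{lemma}

\begin{proof}
Let $\cK$ be the standard maximal compact subgroup of $G(K_v)$. Let $\Pi$ be a unitary representation of $G(K_v)$ without nonzero invariant vectors, and let $\eta,\eta'$ be $\cK$-fixed unit vectors. For compact $\cC'\subset G(K_v)$ we have Howe's bound
\begin{equation}\label{E:Howe}
|\langle\Pi(g)\eta,\eta'\rangle|\ll(1+y)q^{-y}\qquad(g\in\cC'\ba^{\pm y}\cC'),
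\end{equation}
uniformly in $\Pi$. As the exact exponent matters, we recall the argument.

By the Howe--Moore theorem \cite{HM}, the subgroup $\{1+y_1E_{12}+y_2E_{m2}\}\simeq\Delta^2$ fixes no nonzero vector. So the spectral measures of $\eta$ and $\eta'$ are probability measures on the set of nonzero row vectors $(\zeta_1,\zeta_2)\in\Delta^2$. They are invariant under the intersection of $\cK$ with the copy of $\SL_2(\Delta)$ in rows and columns $1,m$, and this compact group is transitive on the projective line over $\Delta$. Hence they give mass zero to the axes, and mass $\ll q^{-|i|}$ to the set where the module of $\zeta_2^{-1}\zeta_1$ lies in $[q^i,q^{i+1})$. By the Cartan decomposition, we may replace $g$ by a diagonal element that multiplies this module by $q^{2y+O(1)}$. The coefficient is then $\ll\sum_{i\in\Z}q^{-|i|/2}q^{-|i-2y|/2}$, which gives (\ref{E:Howe}).

Now write $\psi(\gamma)=\langle\rho(\gamma)\xi,\xi\rangle$. Let $\Pi$ be the representation of $G_S$ by right translations on the functions $F$ that satisfy $F(\gamma g)=\rho(\gamma)F(g)$ and are square integrable modulo $\Gamma$. By strong approximation $\Gamma G(K_v)$ is dense in $G_S$. Since $G_S/G(K_v)$ is connected, $(\ker\rho)G(K_v)$ is dense as well. So the $G(K_v)$-invariant vectors of $\Pi$ are the constant functions with $\rho$-invariant value.

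For a bounded compactly supported function $f\geqslant0$ on $G_S$, put $f^\Gamma(g)=\sum_\gamma f(\gamma^{-1}g)\rho(\gamma)\xi$. Then
$$
\|f^\Gamma\|^2=\sum_{\gamma\in\Gamma}\psi(\gamma)\int_{G_S} f(\gamma^{-1}g)f(g)\,dg .
$$
Since $\psi\geqslant0$, this is monotone in $f$. Choose a compact neighborhood $O$ of the identity with $OO^{-1}\cap\Gamma=\{1\}$, and let $f$ be the characteristic function of $\Omega_y^{-1}O$. Then
$$
\|f^\Gamma\|^2=\vol(O)\Big\|\sum_{c\in\Omega_y}\rho(c)\xi\Big\|^2=\vol(O)\sum_{c,c'\in\Omega_y}\psi(c'^{-1}c).
$$
Put $O'=O\cK$ and $\mathscr B=O'^{-1}\cC\ba^{-y}\cC^{-1}O'$. Then $\vol(O')f\leqslant1_{O'}*1_{\mathscr B}$, so
$$
\|f^\Gamma\|\ll\Big\|\int_{\mathscr B}\Pi(g^{-1})\eta\,dg\Big\|,\qquad\text{where }\ \eta=(1_{O'})^\Gamma .
$$
Both $\eta$ and the integral are $\cK$-fixed, and $\|\eta\|\ll1$. The projection of $\eta$ to the $G(K_v)$-invariant vectors has norm $\ll\av(\psi)^{1/2}\leqslant q^{-y}$. On the orthogonal complement we apply (\ref{E:Howe}), noting that the other factors of $G_S$ commute with $G(K_v)$. We obtain $\|f^\Gamma\|\ll\vol(\mathscr B)(1+y)q^{-y}$, and (\ref{E:vol}) completes the proof.
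\end{proof}

By a \emph{subvariety} we mean a Zariski-closed subset of the affine space $D\otimes_K\overline K$. Its degree is the sum of the degrees of its irreducible components, and is preserved by left and right translations by $G$. We use the following facts (cf.\ \cite{Heintz}): $\deg(Z\cap Z')\leqslant\deg Z\deg Z'$; a subvariety of degree $\leqslant L$ is the zero set of polynomials of degree $\leqslant L$; and any such zero set has degree $\leqslant L^{n^2}$.

\begin{lemma}\label{L:points}
For every subvariety $Z\subset G$ of degree $\leqslant L$ we have
$$
|\Omega_z\cap Z|\ll_L q^{2mz\dim Z/n^2}.
$$
\end{lemma}

\begin{proof}
Let $b,b'\in\Omega_z$ be distinct. Over $\overline{K_v}$, the difference $b-b'$ is the sum of a bounded matrix and of $\alpha^z$ times a bounded matrix of rank $\leqslant2d$. At the other places of $S$ it is bounded. Hence
$$
\prod_{u\in S}|\Nrd(b-b')|_u\ll|\alpha|_v^{2dz}=q^{2z/d}.
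$$
Since $D$ is a division algebra, $\Nrd(b-b')\neq0$. If $b\equiv b'$ modulo a prime $\mathfrak l$ of $\cO(S)$, the product formula therefore gives $(\mathrm N\mathfrak l)^n\ll q^{2z/d}$. So we can choose $\mathfrak l$ with $\mathrm N\mathfrak l\asymp q^{2z/dn}=q^{2mz/n^2}$ such that reduction modulo $\mathfrak l$ is injective on $\Omega_z$. The specialization of $Z$ at a place over $\mathfrak l$ has dimension $\leqslant\dim Z$ and degree $\leqslant L$. Thus it has at most $L(\mathrm N\mathfrak l)^{\dim Z}$ points over $\cO(S)/\mathfrak l$.
\end{proof}

\begin{lemma}\label{L:stab}
There is a neighborhood $W$ of the identity in $G(K_{u_0})$ with the following property. If $H$ is a closed $K$-subgroup of $G$ and $Ht\subset X$ for some $t\in W$, then $\dim H\leqslant n(n-3)/2$.
\end{lemma}

\begin{proof}
Otherwise there are elements $t_i\to1$ and Lie $K_{u_0}$-subalgebras $\mathfrak h_i\subset D_{u_0}$, all of the same dimension $>n(n-3)/2$, such that
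$$
\Nrd(\exp(TY)t_i-\lambda)=(1-\lambda)^n\quad\text{in }K_{u_0}[[T]]\quad\text{for all }Y\in\mathfrak h_i .
$$
The Grassmannian over $K_{u_0}$ is compact, so we may assume that the $\mathfrak h_i$ converge to a Lie subalgebra $\mathfrak h$. Let $Y\in\mathfrak h$ have eigenvalues $y_1,\dots,y_n$. Passing to the limit in each coefficient, we get
$$
\prod_{l=1}^n(\exp(Ty_l)-\lambda)=(1-\lambda)^n\neq 0 .
$$
Embed $\Q(\lambda,y_1,\dots,y_n)$ in $\mathbb C$, so that this becomes an identity of entire functions. If some $y_l\neq0$, the left side has a zero, because $\lambda\neq0$. So $\mathfrak h$ consists of nilpotent elements.

Write $D_{u_0}=M_{m_0}(\Delta_0)$, where $\Delta_0$ is a division algebra of degree $d_0$. By Engel's theorem, the common kernel of $\mathfrak h$ on $\Delta_0^{m_0}$ is nonzero, and it is a $\Delta_0$-subspace. By induction, $\mathfrak h$ is strictly triangular in some $\Delta_0$-basis. Hence $\dim\mathfrak h\leqslant d_0^2m_0(m_0-1)/2=n(n-d_0)/2$, which is a contradiction since $d_0\geqslant3$.
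\end{proof}

\noindent\emph{Proof of Proposition \ref{P:upper}.} Let $W$ be as in Lemma \ref{L:stab}, and put $\delta_i=(20h)^{-i}$. We prove the following statement by induction on $i$: if $Z\subset X$ is a subvariety of dimension $\leqslant i$ and degree $\leqslant L$, then
\begin{equation}\label{E:ind}
\sum_{t\in\gamma\Omega_x\cap Z\cap W}\psi(t)\ll_L q^{(h-1-\delta_i)x}
\end{equation}
for all $\gamma\in\Gamma$, all $x$, and all $\psi\in\cP$ with $\av(\psi)\leqslant q^{-2x}$. The proposition is the case $Z=X$, $\gamma=1$.

For $i=0$ the sum is at most $L$. Let $i>0$. We may assume that $Z$ is irreducible of dimension $i$ and meets $\Gamma\cap W$. If $Z$ is not defined over $K$, its $K$-points lie in its intersection with a different Galois conjugate, and the induction hypothesis applies. So assume that $Z$ is defined over $K$. Then
$$
H=\{g\in G\mid gZ=Z\}=\bigcap_{t\in Z}Zt^{-1}
$$
is a $K$-subgroup of degree $\leqslant L^{n^2}$, and $\dim H\leqslant n(n-3)/2$ by Lemma \ref{L:stab}. Since $d\leqslant2$ and $m\geqslant3$, it follows that
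\begin{equation}\label{E:dimH}
\frac{2m\dim H}{n^2}\leqslant m-\frac3d\leqslant h-\frac52 .
\end{equation}

Put $z=\lfloor\delta_{i-1}x/4h\rfloor$ and $y=x-z$, and note that $\av(\psi)\leqslant q^{-2y}$. By (\ref{E:Omega}), the sum in (\ref{E:ind}) is at most the sum of $\psi(\gamma bc)$ over
$$
\mathscr E=\{(b,c)\in\Omega_z\times\Omega_y\mid\gamma bc\in Z\cap W\}.
$$
Let $\mathscr E_1$ be the set of $(b,c)\in\mathscr E$ for which there is $(b',c)\in\mathscr E$ with $g:=\gamma b'b^{-1}\gamma^{-1}\notin H$. Let $\mathscr E_2=\mathscr E\setminus\mathscr E_1$.

For $(b,c)\in\mathscr E_1$, the point $\gamma bc$ lies in $Z\cap g^{-1}Z$, which has dimension $<i$ and degree $\leqslant L^2$. For each pair $b,b'$ we apply the induction hypothesis to this subvariety and to $\gamma b\Omega_y$. This gives
$$
\sum_{\mathscr E_1}\psi(\gamma bc)\ll_L q^{2hz}q^{(h-1-\delta_{i-1})y}\leqslant q^{(h-1-\delta_{i-1}/2)x}.
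$$

If $(b_0,c)\in\mathscr E_2$, then every $b$ with $(b,c)\in\mathscr E$ lies in $\gamma^{-1}H\gamma b_0$. By Lemma \ref{L:points} and (\ref{E:dimH}), each $c$ therefore occurs in $\ll_Lq^{(h-5/2)z}$ pairs of $\mathscr E_2$. Write $\psi(\cdot)=\langle\rho(\cdot)\xi,\xi\rangle$. The Cauchy--Schwarz inequality, the nonnegativity of $\psi$ and Lemma \ref{L:energy} give
\begin{align*}
\Big(\sum_{\mathscr E_2}\psi(\gamma bc)\Big)^2
&\leqslant|\Omega_z|\sum_{b\in\Omega_z}\Big\|\sum_{c:\,(b,c)\in\mathscr E_2}\rho(c)\xi\Big\|^2\\
&\ll_L q^{hz}q^{(h-5/2)z}\sum_{c,c'\in\Omega_y}\psi(c'^{-1}c)\ \ll\ (1+x)^2q^{2(h-1)x-z/2}.
\end{align*}
So $\mathscr E_2$ contributes $\ll_L(1+x)q^{(h-1-\delta_{i-1}/16h)x}$. Both contributions are within the bound (\ref{E:ind}). \hfill$\Box$

\section{Class numbers and points of the hypersurface: a lower bound}\label{S:Lower}

Fix a datum $(w,e,U,\sigma)$, and keep the notation $\ba$, $q$, $h$. In this section, implied constants and sets called \emph{fixed} are independent of $k$ and $x$.

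\begin{prop}\label{P:lower}
There exist a compact set $\cC\subset G_S$ and a constant $B_0$ such that for every $\varepsilon>0$, all sufficiently large $k$ and all $x\geqslant B_0k$,
$$
|\cT_k\cap\cC\ba^x\cC^{-1}|\gg_\varepsilon p^{-B_0k}q^{(h-1-\varepsilon)x}.
$$
\end{prop}

For a polynomial $R$ of degree $\leqslant n-3$, put
$$
F_R(T)=(1-T)^n+T(T-\lambda)R(T).
$$
Any $t\in D$ with $\Nrd(t-T)=F_R(T)$ lies in $X(K)$, as one sees by setting $T=0$ and $T=\lambda$. We will construct many suitable $R$, and then many elements $t$ for each of them.

\subsection{Auxiliary choices}\label{SS:choices}
Let $D^1_\A$ be the group of ideles of $D$ whose reduced norm has absolute value one. The quotient $D^\times\backslash D_\A^1$ is compact \cite[Ch.\,IV]{Weil}. So $D^1_\A\subset D^\times\cW$ for a compact set of ideles $\cW=\prod_u\cW_u$. Since $D^\times$ is dense in $D_w^\times$, we can arrange that $\cW_w=\GL_n(\cO_w)$.

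Shrinking $U^w$, we may assume that $U=\prod_{u\notin S}U_u$. Choose a finite set $\Sigma\ni u_0$ of places outside $S\cup\{w\}$ such that for $u\notin S\cup\Sigma\cup\{w\}$ we have $D_u=M_n(K_u)$, $\cW_u=\GL_n(\cO_u)$ and $U_u=\SL_n(\cO_u)$. For $u\in\Sigma$ fix a maximal order $\mathfrak O_u$ of $D_u$. There is a positive integer $b_0$ prime to $p$ such that, for all large $k$,
\begin{equation}\label{E:b0}
G(K_u)\cap\big(1+b_0p^{k-j}\,\cW_u\mathfrak O_u\cW_u^{-1}\big)\subset U_u\qquad(u\in\Sigma).
\end{equation}
Put $b=b_0p^k$ and $b'=b_0p^{k-j}$. If $t=1+bY$, then $t^\sharp=1+b'Y$.

One more place is needed to achieve (T3).

\begin{lemma}\label{L:u1}
There exist a place $u_1\notin S\cup\Sigma$, unramified over $\Q$ and prime to $2\nu pb_0$, and a polynomial $R_0\in\cO_{u_1}[T]$ of degree $\leqslant n-3$, with the following property. If $R\equiv R_0\pmod{\varpi_{u_1}}$, then $F_R$ has $n$ roots $t_1,\dots,t_n\in\cO_{u_1}^\times$ with distinct residues, and $t_1/t_2$ generates $\cO_{u_1}^\times/(\cO_{u_1}^\times)^\nu$.
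\end{lemma}

\begin{proof}
Take a monic $R_*\in\Z[T]$ of degree $n-3$ with distinct roots in $\Z\setminus\{0,\lambda\}$. Let $R_0=R_*/\ell$, where $\ell$ is a large prime, unramified in $K$. Then $\ell F_{R_0}\equiv T(T-\lambda)R_*\pmod\ell$. By Hensel's lemma, $F_{R_0}$ has $n-1$ distinct roots in $\Z_\ell$, including a unit $t_2\equiv\lambda$. The remaining root $t_1\in\Q_\ell$ has valuation $-1$.

Let $L$ be the splitting field of $F_{R_0}$ over $K$. Then $t_1/t_2$ has valuation $-1$ at some place of $L$. As $\nu$ divides $|\mu_K|$, the extension $L(\sqrt[\nu]{t_1/t_2})/L$ is cyclic of degree $\nu$. By Chebotarev's theorem, infinitely many primes of $L$ of degree one over $\Q$ are inert in it. We take $u_1$ below one of them, avoiding finitely many places. The required property then holds for $R_0$, and by Hensel's lemma it depends only on $R$ modulo $\varpi_{u_1}$.
\end{proof}

\subsection{The polynomials}
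Put $\tau=\alpha^x$. We call a polynomial $R\in K[T]$ of degree $\leqslant n-3$ \emph{admissible} if it satisfies the following local conditions.

\smallskip

(1) For $u\notin S\cup\Sigma\cup\{u_1\}$, we require $R\in b^n\cO_u[T]$.

(2) For $u\in\Sigma$, we require $R\in p^{-j}b^n(\varpi_u+\varpi_u^2\cO_u[T])$.

(3) At $u_1$, we require $R\in R_0+\varpi_{u_1}\cO_{u_1}[T]$.

(4) For $u\in S\setminus\{v\}$, we require $R$ to lie in a small fixed compact neighborhood of a small positive constant. These are chosen so that $F_R$ is separable and, if $u$ is real and $n$ is even, has no real roots.

(5) At $v$, if $d=1$, we require $R=\tau R_1$. Here $R_1$ lies in a small fixed neighborhood of a monic polynomial of degree $n-3$ with distinct roots in $K_v\setminus\{0,\lambda\}$.

(5$'$) At $v$, if $d=2$ (so $n\geqslant6$ is even), we require $R=\tau R_1+\tau^2T(T-\lambda)R_2$. Here $R_1$ lies in a small fixed neighborhood of zero in the span of $1,T,T^{n-3}$. The polynomial $R_2$ has degree $n-6$ and lies in a small fixed neighborhood of a monic separable polynomial without real roots.

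\smallskip

We describe the roots of $F_R$ at $v$ for large $x$. The limits below are taken as $x\to\infty$, and are uniform in $R_1$ and $R_2$.

Let $d=1$, and let $c_1$ be the leading coefficient of $R_1$. Then
$$
\tau^{-1}F_R(T)\to T(T-\lambda)R_1(T),\qquad \tau^{-n}F_R(\tau T)\to(-T)^n+c_1T^{n-1}.
$$
Simple roots in $K_v$ persist under small perturbations, and the product of the roots of $F_R$ is $1$. So all roots lie in $K_v$. One has size $\asymp|\tau|_v$ and one has size $\asymp|\tau|_v^{-1}$. The others have size $\asymp1$ and mutual distances $\asymp1$. Hence $|\disc F_R|_v^{1/2}\asymp|\tau|_v^{n-1}$.

Let $d=2$, let $c_1$ be the coefficient of $T^{n-3}$ in $R_1$, and let $c_2$ be the leading coefficient of $R_2$. Then
\begin{align*}
\tau^{-n}F_R(\tau T)&\to T^{n-2}(T^2+c_1T+c_2),\\
F_R(T/\tau)&\to1-\lambda R_1(0)T+\lambda^2R_2(0)T^2,\\
F_R(\lambda+T/\tau)&\to(1-\lambda)^n+\lambda R_1(\lambda)T+\lambda^2R_2(\lambda)T^2,\\
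\tau^{-2}F_R(T)&\to T^2(T-\lambda)^2R_2(T).
\end{align*}
The three quadratic polynomials have negative discriminants. So $F_R$ has no real roots. It has a conjugate pair of size and separation $\asymp\tau$, a pair of size and separation $\asymp\tau^{-1}$, and a pair near $\lambda$ with separation $\asymp\tau^{-1}$. Its other roots are near those of $R_2$. Hence $|\disc F_R|_v^{1/2}\asymp\tau^{1+2(n-2)-2}=\tau^{2n-5}$.

To count admissible polynomials, we use the monomial basis if $d=1$. If $d=2$ we use the basis
$$
1,\quad T,\quad T^{n-3},\quad T^{i+1}(T-\lambda)\quad(0\leqslant i\leqslant n-6).
$$
Both are $\Z$-bases of the integral polynomials of degree $\leqslant n-3$. Taking our neighborhoods to be boxes, we see that the conditions place each coordinate in a translate of an adelic box. Its volume is $\gg b^{-n[K:\Q]}|\tau|_v$ for a coordinate of $R_1$, and $\gg b^{-n[K:\Q]}\tau^2$ for a coordinate of $R_2$. Any translate of an adelic box of sufficiently large volume $V$ contains $\gg V$ elements of $K$.

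Consequently, if $x/k$ is large enough, the number of admissible $R$ is $\gg p^{-O(k)}|\tau|_v^{n-2}$ for $d=1$, and $\gg p^{-O(k)}\tau^{2n-7}$ for $d=2$. Note that $q^{(h-1)x}$ equals $|\tau|_v^{2n-3}$ in the first case and $\tau^{4n-12}$ in the second. In both cases, therefore,
\begin{equation}\label{E:sumdisc}
\sum_{R\text{ admissible}}|\disc F_R|_v^{1/2}\gg p^{-O(k)}q^{(h-1)x},\qquad\text{and}\qquad|\disc F_R|_v\ll q^{O(x)}.
\end{equation}

\subsection{Elements with a given polynomial}

\begin{lemma}\label{L:packet}
There is a fixed compact set $\cC_1\subset G_S$ with the following property. For every admissible $R$ and $0<\varepsilon<1/2$, the number of $t\in G(K)\cap\cC_1\ba^x\cC_1^{-1}$ that satisfy $\Nrd(t-T)=F_R(T)$, {\rm (T1)} and {\rm (T2)} is
$$
\gg_\varepsilon p^{-O(k)}|\disc F_R|_v^{1/2-\varepsilon},
$$
where the constant in $O(k)$ does not depend on $\varepsilon$.
\end{lemma}

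\begin{proof}
Consider the polynomial
$$
P(T)=b^{-n}F_R(1+bT)=(-T)^n+(1+bT)(1+b'T)\,p^jb^{-n}R(1+bT).
$$
By (1)--(3) it is integral outside $S$, and up to sign it is Eisenstein at every $u\in\Sigma$. So $E=K[T]/(F_R)$ is a field of degree $n$. It has local degree $n$ at every nonarchimedean place where $D$ ramifies. By (4) and (5$'$), it is complex above every real place where $D$ ramifies. Hence $E$ splits $D$, and so it embeds in $D$. Write $E=K(t)\subset D$ with $\Nrd(t-T)=F_R(T)$, and put $Y=(t-1)/b$. Then $\Nrd(Y-T)=P(T)$.

Elements of $D_u$ with the same separable reduced characteristic polynomial are conjugate. We can therefore choose an idele $g=(g_u)$ of $D$ such that:
\begin{itemize}
\item for $u\notin S\cup\Sigma$, the matrix $g_u^{-1}Yg_u$ is $\GL_n(\cO_u)$-conjugate to the companion matrix of $P$ (for almost all $u$ one can take $g_u=1$);
\item for $u\in\Sigma$, we have $g_u^{-1}Yg_u\in\mathfrak O_u$;
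\item for $u\in S\setminus\{v\}$, the element $g_u^{-1}tg_u$ lies in a fixed compact set;
\item $g_v^{-1}tg_v$ is diagonal, and $\ba^{-x}g_v^{-1}tg_v$ lies in a fixed compact set.
\end{itemize}
The last item uses our description of the roots. When $d=2$, the diagonal entries are one root from each conjugate pair, viewed in $\mathbb C\subset\Delta$. After multiplying an archimedean component by a scalar, we may assume that $g\in D^1_\A$.

Let $\mathbb I^1_E$ be the group of ideles of $E$ of absolute value one. For each $\iota\in\mathbb I_E^1$, choose a factorization $\iota g=\zeta\omega$ with $\zeta\in D^\times$ and $\omega\in\cW$, and put
$$
t(\iota)=\zeta^{-1}t\zeta=\omega(g^{-1}tg)\omega^{-1}\in X(K).
$$
This element satisfies (T1), by (\ref{E:b0}) at the places of $\Sigma$ and by integrality elsewhere. It satisfies (T2), because a companion matrix is not scalar modulo $p$. It also lies in $\cC_1\ba^x\cC_1^{-1}$ for a fixed $\cC_1$. Indeed, $\omega_v$ is the product of a bounded element of $G(K_v)$ and a bounded diagonal matrix, and the latter commutes with $\ba$.

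It remains to count the distinct elements $t(\iota)$. If $t(\iota)=t(\iota')$, then $\zeta'\zeta^{-1}\in E^\times$, and therefore
$$
\iota^{-1}\iota'\in E^\times\mathscr M,\qquad\text{where }\ \mathscr M=\mathbb I_E^1\cap g\cW^{-1}\cW g^{-1}.
$$
So their number is at least $\vol(\mathbb I^1_E/E^\times)/\vol(\mathscr M)$. We use the standard Haar measure, in which the units at each nonarchimedean place have volume one. The numerator is then $\asymp h_E\mathrm{Reg}_E$, the product of the class number and the regulator.

For $u\notin S\cup\Sigma$, the $u$-component of an element of $\mathscr M$ lies in $\cO_u[Y]^\times$, since the integral centralizer of a companion matrix is generated by that matrix. At the places of $E$ over $S\cup\Sigma$, its absolute values are bounded above and below by fixed constants. Also $\cO_u[Y]$ is the maximal order $\cO_{E_u}$ of $E_u=E\otimes_KK_u$ for $u\in\Sigma$, by the Eisenstein condition. Hence
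$$
\vol(\mathscr M)^{-1}\gg\prod_{u\notin S}[\cO_{E_u}^\times:\cO_u[Y]^\times]\geqslant f\prod_{\mathfrak P\mid f}\Big(1-\frac1{\mathrm N\mathfrak P}\Big)\gg_\varepsilon f^{1-2\varepsilon}.
$$
Here $f=\prod_{u\notin S}[\cO_{E_u}:\cO_u[Y]]$, the last product is over primes of $E$, and the middle inequality follows by comparing additive volumes.

The Brauer--Siegel theorem for fields of fixed degree \cite{Brauer} gives $h_E\mathrm{Reg}_E\gg_\varepsilon|d_E|^{1/2-\varepsilon}$, where $d_E$ is the absolute discriminant. So there are $\gg_\varepsilon(f^2|d_E|)^{1/2-\varepsilon}$ distinct elements $t(\iota)$. Finally, $\disc P=b^{-n(n-1)}\disc F_R$, and the product formula together with (4) gives
$$
f^2|d_E|\geqslant\prod_{u\notin S}|\disc P|_u^{-1}=\prod_{u\in S}|\disc P|_u\gg b^{-n(n-1)[K:\Q]}|\disc F_R|_v .
$$
The lemma follows.
\end{proof}

\noindent\emph{Proof of Proposition \ref{P:lower}.} Different polynomials give different elements. So by (\ref{E:sumdisc}), Lemma \ref{L:packet} supplies $\gg_\varepsilon p^{-O(k)}q^{(h-1-\varepsilon)x}$ elements $t\in X(K)\cap\cC_1\ba^x\cC_1^{-1}$ satisfying (T1) and (T2). We now conjugate them so as to obtain (T3).

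Let $\mathscr H\subset G(K_{u_1})$ be the set of $\SL_n(\cO_{u_1})$-conjugates of the elements
$$
\diag(\varpi_{u_1},\varpi_{u_1}^{-1},1,\dots,1)^i,\qquad0\leqslant i<\nu .
$$
It is compact, so by strong approximation $\mathscr H\subset\mathscr DU$ for a fixed finite set $\mathscr D\subset G(K)$.

Let $t$ be one of our elements. By (3) and Lemma \ref{L:u1}, it is $\SL_n(\cO_{u_1})$-conjugate to a diagonal matrix as in Lemma \ref{L:symbol}(b). By both parts of Lemma \ref{L:symbol}, there is $\eta\in\mathscr H$ that commutes with $t$ in $G(\A(S))$ and whose lifts $\widetilde\eta\in\widetilde G$ satisfy
$$
\widetilde\eta^{-1}t\,\widetilde\eta=\kappa(t)^{-1}t=\sigma(t).
$$
Choose $\zeta\in\mathscr D$ and $y\in U$ with $\zeta=\eta y$ in $G(\A(S))$, and put $t'=\zeta^{-1}t\zeta\in X(K)$. In $G(\A(S))$ we have $t'=y^{-1}ty$ and $(t')^\sharp=y^{-1}t^\sharp y$, so $t'$ satisfies (T1) and (T2). In $\widetilde G$ we have $t'=\sigma(y)^{-1}\sigma(t)\sigma(y)$, so $\kappa(t')=1$. Thus $t'\in\cT_k$.

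The map $t\mapsto t'$ is at most $|\mathscr D|$-to-one, and $t'\in\cC\ba^x\cC^{-1}$ for $\cC=\mathscr D^{-1}\cC_1$. \hfill$\Box$

\section{Proof of Theorems A and B}\label{S:Proof}

\noindent\emph{Proof of Theorem A.} First assume (\ref{E:star}), and suppose that $C$ is not central. Take the datum given by Proposition \ref{P:crit}. It determines $X$, and hence the number $\delta$ and the neighborhood $W$ of Proposition \ref{P:upper}. Shrink $U^w$ so that its projection to $G(K_{u_0})$ lies in $W$. The conclusion of Proposition \ref{P:crit} remains valid, and now $\cT_k\subset X\cap W$.

Let $\cC$ and $B_0$ be given by Proposition \ref{P:lower}, and enlarge $\cC$ so that $\Gamma\cC=G_S$. Choose integers $B\geqslant B_0$ and then $M$ such that
$$
q^{\delta B/2}>p^{B_0}\qquad\text{and}\qquad p^M>q^{2B}.
$$
Let $k\equiv e\pmod2$ be large, put $x=Bk$, and let $\psi$ be the function from Proposition \ref{P:crit}. By the choice of $M$, we have $\av(\psi)\leqslant q^{-2x}$. Propositions \ref{P:lower}, \ref{P:crit} and \ref{P:upper}, in this order, give
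$$
p^{-B_0k}q^{(h-1-\delta/2)x}\ll|\cT_k\cap\Omega_x|\ll\sum_{t\in\Omega_x\cap X\cap W}\psi(t)\ll q^{(h-1-\delta)x},
$$
with constants independent of $k$. So $(q^{\delta B/2}p^{-B_0})^k$ is bounded, contradicting the choice of $B$. Thus $C$ is central.

Now let $S$ be as in the theorem. The rank hypothesis forces $n\geqslant3$. If $n\neq4$, let $v$ be any archimedean place. Then either $D_v=M_n(K_v)$, or $n\geqslant6$ is even and $D_v$ is the algebra of quaternionic matrices of size $n/2\geqslant 3$. If $n=4$, let $v\in S$ be a place with $\rk_{K_v}G\geqslant2$, so that $D_v=M_4(K_v)$. In all cases $S_0=V^K_\infty\cup\{v\}$ satisfies (\ref{E:star}), so $C^{(S_0)}(G)$ is central. By Proposition \ref{P:known}(b), it is cyclic of order dividing $|\mu_K|$.

By Proposition \ref{P:known}(a) and the density of $G(K)$, both properties pass to $C^{(S')}(G)$ for every $S'$ with $S_0\subset S'\subset S$. Suppose finally that $S$ contains a nonarchimedean place, or a real place at which $D$ splits. Choose a finite such $S'$ containing this place. Then $C^{(S')}(G)$ is trivial by Proposition \ref{P:known}(b), and so is its quotient $C^{(S)}(G)$. \hfill$\Box$

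\medskip

\noindent\emph{Proof of Theorem B.} If $n\neq4$, then $G$ has rank $\geqslant2$ at every archimedean place. If $S$ is infinite, then it contains a nonarchimedean place where $G$ splits, and the rank there is $n-1\geqslant2$. If $G$ is $K$-anisotropic, then $G=\SL_{1,D}$ for a division algebra $D$, and both assertions follow from Theorem A. If $G$ is $K$-isotropic, they follow from Raghunathan's theorem that $C^{(S)}(G)$ is central when $\rk_SG\geqslant2$ (\cite{Rag1}, \cite{Rag2}), together with the computation of the metaplectic kernel \cite{PR-Met}. \hfill$\Box$

\begin{remark}\label{R:limits}
The condition $m\geqslant3$ is used in all the estimates: in (\ref{E:Howe}), in (\ref{E:dimH}), and in the construction of $F_R$, which needs roots near $\infty$, $0$ and $\lambda$ at the place $v$. Among inner forms of type $\mathsf A$ over number fields, two cases of the higher rank conjecture are thus left open. One is that of quaternion division algebras. The other is that of division algebras of degree $4$ that split at no place of $S$, which forces $K$ to be totally real and $S$ to be finite. For outer forms the construction does not apply as it stands, because $t^\sharp$ need not be unitary when $t$ is.
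\end{remark}

\begin{thebibliography}{99}

\bibitem{ABC} N.C.~Ankeny, R.~Brauer, S.~Chowla, \emph{A note on the class-numbers of algebraic number fields}, Amer. J. Math. \textbf{78}(1956), 51--61.

\bibitem{Brauer} R.~Brauer, \emph{On the zeta-functions of algebraic number fields}, Amer. J. Math. \textbf{69}(1947), 243--250.

\bibitem{ELMV} M.~Einsiedler, E.~Lindenstrauss, Ph.~Michel, A.~Venkatesh, \emph{Distribution of periodic torus orbits on homogeneous spaces}, Duke Math. J. \textbf{148}(2009), 119--174.

\bibitem{Gromov} M.~Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. \textbf{182}, Cambridge Univ. Press, 1993.

\bibitem{Heintz} J.~Heintz, \emph{Definability and fast quantifier elimination in algebraically closed fields}, Theoret. Comput. Sci. \textbf{24}(1983), 239--277.

\bibitem{HM} R.~Howe, C.C.~Moore, \emph{Asymptotic properties of unitary representations}, J. Funct. Anal. \textbf{32}(1979), 72--96.

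\bibitem{HT} R.~Howe, E.-C.~Tan, \emph{Non-Abelian Harmonic Analysis}, Springer, 1992.

\bibitem{LP} M.~Larsen, R.~Pink, \emph{Finite subgroups of algebraic groups}, J. Amer. Math. Soc. \textbf{24}(2011), 1105--1158.

\bibitem{Mats} H.~Matsumoto, \emph{Sur les sous-groupes arithm\'etiques des groupes semi-simples d\'eploy\'es}, Ann. Sci. \'Ecole Norm. Sup. \textbf{2}(1969), 1--62.

\bibitem{Moore} C.C.~Moore, \emph{Group extensions of $p$-adic and adelic linear groups}, Publ. Math. IHES \textbf{35}(1968), 5--70.

\bibitem{Oh} H.~Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. \textbf{113}(2002), 133--192.

\bibitem{PlRa} V.P.~Platonov, A.S.~Rapinchuk, \emph{Algebraic Groups and Number Theory}, Academic Press, 1994.

\bibitem{Pr} G.~Prasad, \emph{Elementary proof of a theorem of Bruhat--Tits--Rousseau and of a theorem of Tits}, Bull. Soc. Math. France \textbf{110}(1982), 197--202.

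\bibitem{PR-Met} G.~Prasad, A.S.~Rapinchuk, \emph{Computation of the metaplectic kernel}, Publ. Math. IHES \textbf{84}(1996), 91--187.

\bibitem{PR-Sur} G.~Prasad, A.S.~Rapinchuk, \emph{Developments on the congruence subgroup problem after the work of Bass, Milnor and Serre}, in: Collected Papers of John Milnor, vol.~V, AMS, 2010, 307--325.

\bibitem{PR} G.~Prasad, A.S.~Rapinchuk, \emph{On the congruence kernel for simple algebraic groups}, Proc. Steklov Inst. Math. \textbf{292}(2016), 216--246; arXiv:1503.03713.

\bibitem{Quint} J.-F.~Quint, \emph{Propri\'et\'e de Kazhdan et sous-groupes discrets de covolume infini}, Travaux Math. \textbf{14}(2003), 143--151.

\bibitem{RadRag} M.M.~Radhika, M.S.~Raghunathan, \emph{On the congruence subgroup problem for anisotropic groups of inner type $A_n$}, Math. Z. \textbf{295}(2020), 583--594.

\bibitem{Rag1} M.S.~Raghunathan, \emph{On the congruence subgroup problem}, Publ. Math. IHES \textbf{46}(1976), 107--161.

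\bibitem{Rag2} M.S.~Raghunathan, \emph{On the congruence subgroup problem, II}, Invent. Math. \textbf{85}(1986), 73--117.

\bibitem{R-MP} A.S.~Rapinchuk, \emph{The Margulis--Platonov conjecture for $\SL_{1,D}$ and $2$-generation of finite simple groups}, Math. Z. \textbf{252}(2006), 295--313.

\bibitem{R26} A.S.~Rapinchuk, \emph{The congruence subgroup property for $S$-arithmetic subgroups of simple algebraic groups when $S$ has positive Dirichlet density}, arXiv:2603.27472.

\bibitem{RT} A.S.~Rapinchuk, W.~Tralle, \emph{On almost strong approximation in reductive algebraic groups}, arXiv:2503.00696.

\bibitem{Segev} Y.~Segev, \emph{On finite homomorphic images of the multiplicative group of a division algebra}, Ann. of Math. \textbf{149}(1999), 219--251.

\bibitem{SS} Y.~Segev, G.M.~Seitz, \emph{Anisotropic groups of type $A_n$ and the commuting graph of finite simple groups}, Pacific J. Math. \textbf{202}(2002), 125--225.

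\bibitem{Serre} J-P.~Serre, \emph{Le probl\`eme des groupes de congruence pour $\SL_2$}, Ann. of Math. \textbf{92}(1970), 489--527.

\bibitem{Weil} A.~Weil, \emph{Basic Number Theory}, 3rd edition, Springer, 1974.

\end{thebibliography}

\end{document}
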